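# Making Betti numbers symplectic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every triple $(b_1,b_2,b_3)$ with $b_2\ge 2$ and $b_3$ even is the triple of Betti numbers of a closed symplectic $6$-manifold. In the opposite direction, in each even dimension at least four there is a symplectic ball which embeds in no closed symplectic manifold.

## 1 Introduction

### Closed symplectic manifolds

A closed symplectic manifold of dimension $2n$ carries an almost complex structure and a class $a\in H^2$ with $a^n>0$. For $n>2$ no further restriction on its topology is known. Eliashberg and Murphy [EM] showed that for cobordisms with an overtwisted concave end the formal conditions are sufficient. The corresponding problem for closed manifolds is open.

Thurston [Th] raised the cohomological form of this problem. Its first instance is to decide which Betti numbers occur. In dimension six Poincaré duality leaves the three numbers $b_1,b_2,b_3$, and the evident conditions are that $b_2\geq1$ and that $b_3$ is even. Our main result says that there are no other conditions once $b_2\geq 2$.

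**Theorem 1.1.** *Let $b_1\ge0$, $b_2\ge2$ and $b_3\geq 0$ be integers, with $b_3$ even. There is a closed connected symplectic $6$-manifold $X$ with these Betti numbers and with free fundamental group. If $b_1>0$, then $X$ can be chosen to have the rational cohomology ring of*
$$(\mathbb{CP}^2\times S^2)\;\#\;b_1\,(S^1\times S^5)\;\#\;\tfrac{b_3}{2}\,(S^3\times S^3)\;\#\;(b_2-2)\,\mathbb{CP}^3 .$$

A Kähler threefold satisfies $b_3\ge b_1$. Theorem 1.1 shows that nothing of this inequality remains in the symplectic category.

**Corollary 1.2.** *There are closed symplectic $6$-manifolds with $b_2=2$, $b_3=0$ and arbitrarily large $b_1$.*

*Remark.* Theorem 1.1 falls short of the existence problem. It prescribes rational cohomology rather than a smooth manifold, it concerns dimension six only, and it leaves out $b_2=1$.

The proof constructs a symplectic handle which changes rational homology exactly as a connected sum with $S^1\times S^5$ does. The handle is a Hamiltonian circle manifold whose reduced spaces are K3 surfaces. It has $23$ fixed spheres, whose classes span the second cohomology of the K3 surface and add up to zero. Such spheres cannot be simultaneously symplectic. They can be symplectic one after another, because the positive cone of the K3 lattice is connected.

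### Overtwisted ends cannot be closed up

One might hope to reach closed manifolds by finding a long piece of an overtwisted symplectization inside one of them, and then applying [EM] in that piece. The same theorem shows that this is impossible.

**Theorem 1.3.** *For every $n\ge2$ the symplectization of an overtwisted contact structure on $\mathbb R^{2n-1}$ contains a closed $2n$-ball which has no symplectic embedding into any closed symplectic $2n$-manifold.*

Thus even the extension problem from a ball has no $h$-principle on closed manifolds. By contrast, every symplectic domain with convex boundary embeds in a closed manifold [CE, La].

### Historical remarks

Gompf [Go] realized all finitely presented groups by closed symplectic manifolds, and our gluings are versions of his symplectic sum. The passage of a reduced space through a critical level is described in [GS].

The closest earlier constructions are those of McDuff [McD] and Tolman [To]. They obtained non-Hamiltonian circle actions by closing up a family of reduced spaces, which were tori in the first case and K3 surfaces, controlled by the Torelli theorem, in the second. Geiges [Ge] used the connectedness of the positive cone to obtain two convex ends. The use of Ratner's theorem to move a symplectic class is taken from Entov and Verbitsky [EV]. What is added here is a handle which creates no homology in degrees $2$, $3$ and $4$.

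For embeddings into $\mathbb C^n$, $n\geq 3$, the conclusion of Theorem 1.3 follows from the exact Lagrangians of [Mu].

## 2 Topological and symplectic preliminaries

Cohomology has rational coefficients unless stated otherwise.

### 2.1 The K3 surface

Let $F$ be the smooth oriented K3 surface and let
$$\Lambda=H^2(F;\mathbb Z)\cong U\oplus U\oplus U\oplus E_8\oplus E_8 .$$
Here $E_8$ is negative definite, and the $i$-th copy of $U$ has a basis $p_i,q_i$ with $p_i^2=q_i^2=0$ and $p_i\cdot q_i=1$. A *root* is a vector of square $-2$. Let $O^+(\Lambda)$ be the group of isometries preserving the orientation of positive $3$-planes. It contains the reflections in roots.

A *period* is a positive definite $3$-plane $V\subset\Lambda_{\mathbb R}$ which is orthogonal to no root. For a hyperkähler metric $g$ on $F$, the classes of the self-dual harmonic forms make up a period $V(g)$. If $0\neq\kappa\in V(g)$, then the harmonic representative $\omega(g,\kappa)$ is symplectic. We use the Torelli theorem and the surjectivity of the period map in the following form, see [BHPV, Ch. VIII] and [Be, §12.K].

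**Theorem 2.1.**

1. *A piecewise smooth path of periods starting at $V(g)$ has the form $V(g_t)$ for a piecewise smooth path of hyperkähler metrics starting at $g$.*
2. *If $V(g')=\phi V(g)$ with $\phi\in O^+(\Lambda)$, then there is a diffeomorphism $f$ of $F$ such that $f^*=\phi$ and $f^*g$ is a constant multiple of $g'$.*

**Lemma 2.2.** *Let $\kappa^2>0$, and let $C\in\Lambda$ be primitive with $C^2\ge-2$ and $\kappa\cdot C>0$. A generic positive $3$-plane $V\ni\kappa$ is a period with the following property. If $V(g)=V$, then $\omega(g,\kappa)$ tames a complex structure $J$ for which $C$ is the class of a smooth connected curve.*

*Proof.* For each $x\in\Lambda\setminus\mathbb ZC$ the vector $x-\frac{\kappa\cdot x}{\kappa\cdot C}\,C$ is a non-zero element of $\kappa^\perp$. Choose $V$ orthogonal to none of these countably many vectors. Then $V$ is a period.

Let $J$ be the parallel complex structure whose Kähler class is a positive multiple of the projection of $C$ to $V$. Since $\kappa\cdot C>0$, the form $\omega(g,\kappa)$ is a positive multiple of the Kähler form plus the real part of a $(2,0)$-form. Hence it tames $J$.

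By the choice of $V$, the Picard group of $(F,J)$ is $\mathbb ZC$. By Riemann–Roch the class $C$ is effective, and every divisor in this class is reduced and irreducible. If $C^2=-2$, this divisor is a smooth rational curve. If $C^2\ge0$, the linear system has no base points and its general member is smooth [Hu, Ch. 2 and 17]. ∎

We also need two facts about lattices. A vector of a lattice $L$ is *unimodular* if its product with some vector of $L$ is $1$. The first fact is Eichler's criterion: if $L$ is even and contains $U\oplus U$, then its isometry group is transitive on the unimodular vectors of any given square [GHS, Prop. 3.3]. For the second, call a real vector *irrational* if it is not proportional to a lattice vector.

**Theorem 2.3** ([Ra], see also [EV]). *Let $L$ be a lattice of signature $(3,q)$ with $q\ge2$, and let $\Gamma\subset O(L)$ have finite index. If $\kappa\in L_{\mathbb R}$ is irrational and $\kappa^2>0$, then $\Gamma\kappa$ is dense in the quadric $\{x^2=\kappa^2\}$.*

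Indeed, the identity component of the stabilizer of $\kappa$ is generated by unipotent elements and is a maximal connected subgroup. By Ratner's theorem the orbit is therefore closed or dense. By Borel's density theorem, a closed orbit forces $\kappa$ to be proportional to a lattice vector.

### 2.2 Necks

Suppose that boundary components of two symplectic manifolds are identified by an orientation reversing diffeomorphism which matches the restrictions of the symplectic forms. Then the union is symplectic, by the neighborhood theorem for hypersurfaces. The same holds equivariantly. All gluings below are of this kind.

**Definition.** A *profile* is a continuous piecewise linear path $\kappa_t\in\Lambda_{\mathbb R}$, $t\in[a,b]$, with corners at $a<t_1<\dots<t_k<b$, such that

- $\kappa_t^2>0$ for all $t$;
- the successive slopes $e_0,\dots,e_k$ belong to $\Lambda$;
- each $C_i=e_{i-1}-e_i$ is primitive and satisfies $C_i^2\ge-2$ and $\kappa_{t_i}\cdot C_i>0$.

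We call $C_1,\dots,C_k$ the *walls* of the profile, and $1+C_i^2/2$ the *genus* of $C_i$.

**Proposition 2.4.** *Let $\kappa_t$ be a profile, let $g_a$ be a hyperkähler metric with $\kappa_a\in V(g_a)$, and let $V_b$ be a period containing $\kappa_b$. Then there are a hyperkähler metric $g_b$ with $V(g_b)=V_b$, and a compact symplectic $6$-manifold $N$ with a Hamiltonian circle action and a moment map $t:N\to[a,b]$, such that*

1. *the regular levels are circle bundles over $F$, with curvature class $e_i$ between the $i$-th wall and the next;*
2. *$\partial N$ consists of the levels $a$ and $b$, where the reduced forms are $\omega(g_a,\kappa_a)$ and $\omega(g_b,\kappa_b)$;*
3. *the fixed point set consists of one connected surface in the class $C_i$ at each level $t_i$.*

We call $N$ the *neck* of the profile.

*Proof.* Choose periods $V_{t_i}\ni\kappa_{t_i}$ as in Lemma 2.2. Over each linear segment of the profile, the positive $3$-planes containing $\kappa_t$ form a bundle with contractible fiber. The planes orthogonal to a root form a locally finite union of submanifolds of codimension at least two in its total space. A generic section with prescribed endpoints avoids them.

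We obtain a path of periods $V_t\ni\kappa_t$ from $V(g_a)$ to $V_b$, passing through the chosen $V_{t_i}$. Lift it to metrics $g_t$ by Theorem 2.1, and put $\omega_t=\omega(g_t,\kappa_t)$.

*Between the walls.* On an interval where the slope is $e$, take the principal $\mathbb R/\mathbb Z$-bundle over $F$ with curvature class $e$. Choose connection forms $\alpha_t$ with $d\alpha_t=\dot\omega_t$. Then $\omega_t+dt\wedge\alpha_t$ is an invariant symplectic form with moment map $t$ and reduced forms $\omega_t$.

*Near a wall.* Shift the parameter so that $t_i=0$. Let $J$ and the curve $C$ be given by Lemma 2.2. Let $s$ be a holomorphic section of $\mathcal O(C)$ vanishing transversely along $C$.

Choose Hermitian line bundles with connections $E_1,E_2$ such that $c_1(E_1)=-e_i$ and $E_1\otimes E_2=\mathcal O(C)$, the latter carrying its Chern connection. Their angular forms $\theta_1,\theta_2$, of period one, satisfy
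$$[d\theta_1]=e_i,\qquad [d\theta_2]=-e_{i-1}.$$
The connections and $J$ define an almost complex structure on $E_1\oplus E_2$. Near the zero section it is tamed by
$$\Omega=\omega_0+d\big(|x|^2\theta_1+|y|^2\theta_2\big),\qquad (x,y)\in E_1\oplus E_2 .$$

The equation $xy=s$ defines a smooth almost complex submanifold. The circle acts on it by $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$, with moment map $t=|x|^2-|y|^2$ and fixed point set $C$. Put
$$W=\{xy=s,\ |t|\le\varepsilon\}.$$
If $\varepsilon$ and $\max|s|$ are small, then $\Omega$ is symplectic on $W$.

For $t\ne0$ the reduced space is $F$. The complex tangencies of the level set project isomorphically and complex linearly onto $TF$, so the reduced form tames $J$. On a level $t>0$ we have
$$\Omega=\omega_0+t\,d\theta_1+d\big(|y|^2(\theta_1+\theta_2)\big).$$
Up to a constant factor, the last bracket equals $|x|^{-2}\operatorname{Im}\langle\nabla s,s\rangle$, which is a smooth $1$-form on $F$. So the reduced class is $\kappa_0+te_i=\kappa_t$. The same computation gives $\kappa_0+te_{i-1}=\kappa_t$ for $t<0$.

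For small $\varepsilon$ the forms $\omega_{\pm\varepsilon}$ also tame $J$. They are cohomologous to the reduced forms of $W$ at the levels $\pm\varepsilon$, and hence isotopic to them by Moser's theorem. Thus $W$ can be glued to the two adjacent pieces. ∎

### 2.3 Topology of a neck

**Lemma 2.5.** *Let $N$ be the neck of a profile with $k\ge1$ walls.*

1. *$N$ is simply connected and $\chi(N)=\sum\chi(C_i)$.*
2. *$H^2(N)$ is the quotient of*
$$\{(x_0,\dots,x_k)\in\Lambda_{\mathbb Q}^{k+1}:\ x_i-x_{i-1}\in\mathbb QC_i\}$$
*by the line spanned by $(e_0,\dots,e_k)$. The restrictions of a class to the bottom and the top of $N$ are the pull-backs of $x_0$ and $x_k$.*
3. *If $e_0=0$ and $z\in H^3(N)$, then the integral of $z$ over the circles of the bottom $F\times S^1$ is a class in $H^2(F)$ orthogonal to all the walls.*

*Proof.* The moment map is a Morse–Bott function whose critical surfaces have index two. So $\pi_1(N)$ is a quotient of the fundamental group of the bottom. That group is generated by an orbit, which contracts to a fixed point in $N$. The Euler characteristic of $N$ equals that of its fixed point set. This proves (1).

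The piece $W$ around the $i$-th wall retracts equivariantly to its level $W_0=\{t=0\}$. The action on $W_0$ is free outside $C_i$, and the quotient is $F$. Therefore $H^*_{S^1}(W_0,C_i)=H^*(F,C_i)$. Comparing the exact sequences of the two pairs gives
$$H^1_{S^1}(W)=0,\qquad H^2_{S^1}(W)=H^2(F)\oplus\mathbb Qu ,$$
where $u$ generates $H^2(BS^1)$. With a suitable sign of $u$, the class $x+\lambda u$ restricts to $x+\lambda e_{i-1}$ and $x+\lambda e_i$ at the two ends of $W$.

Since $H^1(F)=0$, the Mayer–Vietoris sequence shows that $H^1_{S^1}(N)=0$. It also identifies $H^2_{S^1}(N)$ with the space of tuples in (2), and $u$ with $(e_0,\dots,e_k)$. The Gysin sequence now gives $H^2(N)=H^2_{S^1}(N)/\mathbb Qu$, which is (2).

For (3), the Gysin map sends $z$ to a class in $H^2_{S^1}(N)$ annihilated by $u$. Multiplication by $u$ is injective on the equivariant cohomology of a fixed surface, so this class vanishes on every $C_i$. In the notation above, this means that $\lambda=0$ and $x\cdot C_i=0$ at each wall. Hence all entries of the tuple are equal, and their common value is orthogonal to every wall. This common value is the required fiber integral. ∎

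## 3 Proof of Theorem 1.1

Blowing up a point raises $b_2$ by one and adds a summand $\mathbb{CP}^3$, so we may assume that $b_2=2$. Write $b_1=g$ and $b_3=2h$. If $g=0$, blow up $\mathbb{CP}^3$ along a smooth curve of genus $h$. From now on $g\ge1$.

### 3.1 Construction of handles

A *handle at $\kappa$ with holonomy $\phi\in O^+(\Lambda)$* is a profile which starts at $\kappa$, ends at $\phi(\kappa)$, and has $e_0=e_k=0$.

For any profile with $e_0=e_k=0$ we have
$$\sum C_i=0,\qquad \kappa_b-\kappa_a=\sum t_iC_i. \tag{3.1}$$

Fix a root $\delta$ in the last summand $E_8$. Let $L$ be either $\Lambda$ or $\delta^\perp$. Thus $L=U\oplus U\oplus U\oplus R$, where $R$ is $E_8\oplus E_8$ or $E_8\oplus E_7$. Let $\Gamma_L$ be $O^+(\Lambda)$ in the first case, and the stabilizer of $\delta$ in $O^+(\Lambda)$ in the second. It acts on $L$ through a subgroup of finite index in $O(L)$.

**Proposition 3.1.** *For each $h\ge0$ there is an open set $O(L,h)\subset L_{\mathbb R}$ with the following properties. It contains every irrational vector of positive square. At each of its points there is a handle with holonomy in $\Gamma_L$ and with exactly $\operatorname{rk}L+1$ walls. These walls span $L_{\mathbb Q}$. One of them has genus $h$ and the others have genus zero.*

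*Proof.* Call a profile in $L_{\mathbb R}$ *balanced* if

- $e_0=e_k=0$ and $\kappa_a^2=\kappa_b^2$;
- the vector $d=\kappa_b-\kappa_a$ has positive square;
- the walls are unimodular vectors of $L$, and they span a space of dimension $k-1$.

*Step 1. A balanced profile with four walls.* Put $C=p_1-q_1$ and $C'=3q_1+p_2-q_2$. These are roots with $C\cdot C'=3$. Take the walls
$$C,\qquad C',\qquad p_3-C,\qquad -p_3-C'$$
at the times $0,1,5,6$. They are unimodular roots, their sum is zero, and they span a space of dimension three.

Start at $\kappa=q_1+4q_2+M(p_2+q_2)$, so that $\kappa\cdot C=1$, $\kappa\cdot C'=4$ and $\kappa\cdot p_3=0$. The corners of the path are
$$\kappa,\qquad \kappa-C,\qquad \kappa-5C-4C',\qquad \kappa-5C-5C'-p_3 .$$
Each corner has product $1$ with its wall. For large $M$ the whole path has positive square. Finally $d^2=50$ and $2\kappa\cdot d=-50$, so the two endpoints have equal squares.

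*Step 2. Splitting a wall.* Take a balanced profile whose walls span a proper subspace $S\subset L_{\mathbb Q}$. Let $C$ be one of its walls of genus zero, located at time $\tau$, and let $j\ge0$. We will replace $C$ by two walls, of genus $0$ and $j$, keeping the profile balanced.

By Eichler's criterion we can choose a new decomposition of $L$ in which $C=p_1-q_1$. Let $v\in\{p_2,q_2\}$ and $w\in\{p_3,q_3\}$. The plane spanned by $v$ and $w$ is isotropic, so it does not contain $d$. Hence the functions $x\mapsto x\cdot v$ and $x\mapsto x\cdot w$ are linearly independent on $d^\perp$. A small translation by a vector of $d^\perp$ keeps the profile balanced. After a generic such translation, the numbers $\kappa_\tau\cdot v$ and $\kappa_\tau\cdot w$ are independent over $\mathbb Q$ for all four choices of $(v,w)$.

For a root $\rho\in R$ and integers $m,n$ consider
$$D=(j+1)p_1+\rho+mv+nw .$$
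Both $D$ and $C-D$ are unimodular, and
$$D^2=-2,\qquad (C-D)^2=2j-2 .$$
For fixed $\rho,v,w$ the numbers $\kappa_\tau\cdot D$ are dense in $\mathbb R$. Therefore the pairs $(m,n)$ satisfying
$$0<\kappa_\tau\cdot D<\kappa_\tau\cdot C \tag{3.2}$$
do not lie on a line. So the vectors $D$ satisfying (3.2) span a space containing $v$, $w$ and $(j+1)p_1+\rho$. As $\rho$, $v$ and $w$ vary, these vectors together with $C$ span $L_{\mathbb Q}$. We can thus choose $D\notin S$ satisfying (3.2).

Replace $C$ by the walls $D$ and $C-D$ at the times $\tau$ and $\tau+\varepsilon$. For small $\varepsilon$ the result is a profile, by (3.2). The vector $d$ and the number $\kappa_b^2-\kappa_a^2=2\kappa_a\cdot d+d^2$ change by $O(\varepsilon)$. A translation of size $O(\varepsilon)$ in the direction of $d$ makes this number zero again. The number of walls and the dimension of their span have both grown by one, so the new profile is balanced.

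*Step 3. Closing up.* Apply Step 2 once with $j=h$, and then with $j=0$ until the walls span $L_{\mathbb Q}$. There are now $\operatorname{rk}L+1$ walls, with the required genera.

Keep these walls fixed and vary the starting point and the times $t_i$. The conditions defining a profile are open. By (3.1), the pairs of endpoints $(\kappa_a,\kappa_b)$ therefore fill an open set $\mathcal U\subset L_{\mathbb R}\times L_{\mathbb R}$. This set is invariant under positive scaling and contains a pair with equal squares.

Let $O(L,h)$ be the set of those $\kappa$ for which $(\gamma\kappa,\gamma'\kappa)\in\mathcal U$ for some $\gamma,\gamma'\in\Gamma_L$. It is open. By Theorem 2.3 it contains every irrational vector of positive square. Applying $\gamma^{-1}$ to a profile from $\gamma\kappa$ to $\gamma'\kappa$ gives a handle at $\kappa$ with holonomy $\gamma^{-1}\gamma'$. ∎

### 3.2 A piece with small second cohomology

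Realize $F$ as a smooth quartic in $\mathbb{CP}^3$. By Eichler's criterion we may assume that its hyperplane class is $H=p_1+2q_1$.

Let $A_0$ be the complement of a standard symplectic tubular neighborhood of $F$. Then $H^1(A_0)=H^2(A_0)=0$ and $\chi(A_0)=-20$, and $\pi_1(A_0)$ is generated by the meridian of $F$. A collar of $\partial A_0$ has a free Hamiltonian circle action, and the reduced class grows outward with slope $4H$.

Rescale the symplectic form so that the reduced class on $\partial A_0$ is $2H$. The reduced form is Kähler. By the theorems of Yau and Moser it is isotopic to $\omega(g_a,2H)$ for a hyperkähler metric $g_a$.

The roots
$$B_1=4p_1+p_2-q_2,\qquad B_2=8q_1-p_2+q_2$$
satisfy $B_1+B_2=4H$ and $B_1\cdot B_2=34$. They span a plane $\Pi\subset\delta^\perp\otimes\mathbb Q$.

For $1<t_1<t_2<2$ consider the path which starts at $2H$ at time $\frac12$ with slope $4H$, and which has the walls $B_1,B_2$ at the times $t_1,t_2$. It equals $4tH$ for $t\le t_1$, equals $t_1B_1+tB_2$ for $t_1\le t\le t_2$, and is then constant at
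$$\kappa=t_1B_1+t_2B_2 .$$
Its square is positive, and its products with the two walls at the corners are $32t_1$ and $34t_1-2t_2$. So it is a profile.

If $t_1/t_2$ is irrational, then $\kappa$ belongs to both open sets $O(\Lambda,0)$ and $O(\delta^\perp,h)$. Hence we can choose **rational** $t_1,t_2$ for which $\kappa$ belongs to both. Fix this choice.

Glue the neck of this profile to $A_0$ and call the result $A$. Its boundary is $F\times S^1$, with reduced form $\omega_0=\omega(g_0,\kappa)$ for some hyperkähler metric $g_0$.

**Lemma 3.2.** *The manifold $A$ is simply connected and $\chi(A)=-16$. Restriction to the boundary maps $H^2(A)$ isomorphically onto $\Pi$.*

*Proof.* The first two statements follow from Lemma 2.5(1). We have $H^1(\partial A_0)=0$ and $H^2(\partial A_0)=\Lambda_{\mathbb Q}/\mathbb QH$. By the Mayer–Vietoris sequence and Lemma 2.5(2), the space $H^2(A)$ consists of the classes $(x_0,x_1,x_2)$ with $x_0\in\mathbb QH$. Each of these has a unique representative with $x_0=0$. Such a representative is determined by $x_2$, which ranges over $\Pi$. ∎

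### 3.3 Assembling the manifold

Use Proposition 3.1 to choose $g$ handles at $\kappa$.

- The first has $22$ walls, which span $\delta^\perp\otimes\mathbb Q$. One wall has genus $h$ and the others have genus zero. Its holonomy $\phi$ fixes $\delta$.
- Each of the other $g-1$ has $23$ walls of genus zero, which span $\Lambda_{\mathbb Q}$.

We now change the holonomy of the first handle. The orthogonal complement of $\kappa$ in $(U\oplus U\oplus U)_{\mathbb Q}$ is non-degenerate and contains the isotropic vector $p_3$. It is therefore spanned by isotropic vectors. So it contains an isotropic lattice vector $y$ which is not orthogonal to $\Pi$.

Let $r$ be the reflection in the root $\delta+y$. It fixes $\kappa$, so $\phi_1=\phi r$ is also a holonomy for the first handle. For $x\in\Pi$ we have
$$\delta\cdot(\phi_1x-x)=\delta\cdot r(x)=-2\,x\cdot y . \tag{3.3}$$
This vanishes exactly when $x\in\mathbb Q\kappa$. Denote the other holonomies by $\phi_2,\dots,\phi_g$.

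Let $N_j$ be the neck of the $j$-th handle, constructed with initial metric $g_0$ and final period $\phi_jV(g_0)$. Both of its boundary components are copies of $F\times S^1$. The reduced form at the bottom is $\omega_0$. By Theorem 2.1(2), the reduced form at the top is $f_j^*\omega_0$ for a diffeomorphism $f_j$ with $f_j^*=\phi_j$.

Let $\Sigma$ be a sphere with $2g+1$ holes, and give $F\times\Sigma$ the sum of $\omega_0$ and an area form. Glue $A$ to one of its boundary components. Glue the two ends of each $N_j$ to two of the remaining components, using the identity of $F$ at the bottom and $f_j$ at the top. In each case identify the circles so as to reverse the boundary orientations. The result is a closed connected symplectic $6$-manifold $X$.

### 3.4 The cohomology of $X$

*The fundamental group.* The pieces $A$ and $N_j$ are simply connected, and $\pi_1(F\times\Sigma)$ is generated by the boundary circles. By van Kampen's theorem $\pi_1(X)$ is free of rank $g$.

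*The second Betti number.* Apply the Mayer–Vietoris sequence to $F\times\Sigma$ and its complement. In degree one, the restriction map $H^1(\Sigma)\to H^1(\partial\Sigma)$ has a one-dimensional cokernel. It contributes the class $f\in H^2(X)$ dual to $F\times\mathrm{pt}$. Consequently $H^2(X)/\mathbb Qf$ is the space of compatible collections of classes on the pieces.

Such a collection restricts to some $x\in\Lambda_{\mathbb Q}$ on $F\times\Sigma$. By Lemma 3.2, the class $x$ extends over $A$ exactly when $x\in\Pi$, and the extension is unique.

By Lemma 2.5(2), the class $x$ extends over $N_j$ exactly when $\phi_jx-x$ lies in the span of the walls. This extension is also unique, because the only linear relation among the walls is $\sum C_i=0$, and that relation corresponds to $(e_0,\dots,e_k)$.

For $j\ge2$ there is thus no condition on $x$. For $j=1$ the condition is $x\in\mathbb Q\kappa$, by (3.3). Hence $b_2(X)=2$.

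*The third Betti number.* Adding the Euler characteristics of $F\times\Sigma$, of $A$ and of the necks gives
$$\chi(X)=24(1-2g)-16+(44-2h)+46(g-1)=6-2g-2h .$$
On the other hand $\chi(X)=2-2g+4-b_3(X)$. Therefore $b_3(X)=2h$.

*The ring structure.* Let $x\in H^2(X)$ restrict to $\kappa$ on $F$. Then $f^2=0$ and $\int_Xfx^2=\kappa^2\ne0$. After adding a multiple of $f$ to $x$ we may assume that $x^3=0$. So the cubic form of $X$ is rationally equivalent to that of $\mathbb{CP}^2\times S^2$.

A basis $\vartheta_1,\dots,\vartheta_g$ of $H^1(X)$ is dual to the bottoms $F\times S^1$ of the necks $N_j$. These hypersurfaces are disjoint, so all products $\vartheta_i\vartheta_j$ vanish. For $w\in H^2(X)$ and $z\in H^3(X)$ we have
$$\int_X\vartheta_j\,w\,z=\pm\,w|_F\cdot\int_{S^1}z .$$
Here $w|_F$ is a multiple of $\kappa$, and $\kappa$ lies in the span of the walls of every handle. By Lemma 2.5(3) the right-hand side is zero. Thus $H^1(X)\cdot H^2(X)=0$.

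Poincaré duality now determines all the remaining products. The ring $H^*(X)$ is that of
$$(\mathbb{CP}^2\times S^2)\,\#\,g\,(S^1\times S^5)\,\#\,h\,(S^3\times S^3).$$
This proves Theorem 1.1. ∎

## 4 Proof of Theorem 1.3

We use three known results.

**(a)** Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure. Two contact structures which agree near a closed set, are overtwisted on its connected complement, and are homotopic relative to a neighborhood of that set as almost contact structures, are isotopic relative to it [BEM].

**(b)** Let $W$ be a connected sutured cobordism of dimension $2n\ge4$ with non-empty $\partial_\pm W$. Suppose that $W$ has a non-degenerate $2$-form which near $\partial W$ is the differential of a Liouville form, whose Liouville field points inward along $\partial_-W$ and outward along $\partial_+W$. Suppose also that the induced contact structures are overtwisted on every component of $\partial_\pm W$. Then $W$ has a Liouville cobordism structure inducing the same contact structures [EM, Theorem 3.1].

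**(c)** A closed overtwisted contact manifold has no strong symplectic filling [SSZ].

Let $\xi=\ker\alpha$ be an overtwisted contact structure on $\mathbb R^{2n-1}$. Let $D$ be a round closed ball whose interior is overtwisted.

**Lemma 4.1.** *Let $\sigma$ be a germ along $\partial D$ of a coorientation preserving contactomorphism of $(D,\xi)$ which is the identity on $\partial D$. Then $\sigma$ extends to a contactomorphism of $D$.*

*Proof.* The germs $(1-t)\,\mathrm{id}+t\sigma$ extend to a smooth isotopy $\sigma_t$ of $D$ which is fixed on $\partial D$ and supported in a thin collar. The contact forms $\alpha_t=\sigma_t^*\alpha$ all have the same restriction to $\partial D$, and $\ker\alpha_1=\xi$ near $\partial D$.

At a point of $\partial D$, consider the pairs $(\beta,\eta)$ of a $1$-form and a $2$-form which agree with $(\alpha,d\alpha)$ on $T\partial D$ and satisfy $\beta\wedge\eta^{n-1}>0$. They form a convex set, since $\beta\wedge\eta^{n-1}$ depends linearly on the normal components. So the loop of almost contact structures along $\partial D$ defined by $(\alpha_t,d\alpha_t)$ is contractible.

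It follows that $\xi$ and $\sigma_1^*\xi$ are homotopic as almost contact structures relative to a neighborhood of $\partial D$. By (a) they are isotopic relative to a neighborhood of $\partial D$. Composing $\sigma_1$ with this isotopy gives the required extension. ∎

Choose a function $\psi\ge0$ on $D$ whose zero set is $\partial D$ and which vanishes there transversely. Consider the sutured cobordism
$$W_0=\{(x,s)\in D\times\mathbb R:\ |s|\le\psi(x)\}$$
with the Liouville form $e^s\alpha$. Remove a small open ball from the interior of $W_0$, and call the result $W$. Declare the new boundary sphere $S$ to be a component of $\partial_+W$.

By (a), the almost contact structure induced on $S$ is homotopic to an overtwisted contact structure. We can therefore deform the non-degenerate form near $S$ so that (b) applies. We obtain a Liouville form on $W$ for which $S$ is a convex overtwisted boundary component, and which induces $\xi$ on both outer faces.

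Near the suture, the Liouville flow carries the lower face to the upper face by a germ as in Lemma 4.1. Reparametrize the upper face by an extension of this germ, so that the germ becomes the identity.

The Liouville form now restricts to $h_-\alpha$ and $h_+\alpha$ on the two faces. Near the suture, $W$ is the region $\log h_-\le s\le\log h_+$ of the symplectization. By attaching a piece of the symplectization to the upper face, away from the suture, we can arrange that $h_-<h_+$ on the whole interior of $D$. Then the domain
$$K=\{(x,s)\in D\times\mathbb R:\ \log h_-(x)\le s\le\log h_+(x)\}$$
has the same symplectic germ along its boundary as $W$ has along $\partial W\setminus S$.

Let $B$ be a smooth closed ball in the symplectization of $(\mathbb R^{2n-1},\xi)$ which contains $K$ in its interior. Suppose that $B$ embeds symplectically in a closed symplectic $2n$-manifold. Cut out $K$ and glue in $W$. The result is a compact symplectic manifold whose entire boundary is the convex overtwisted sphere $S$. This contradicts (c). ∎
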